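\documentclass[12pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\tA}{\widetilde{\mathscr{A}}}
\newcommand{\pA}{\mathscr{A}^{\mathrm{perf}}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sF}{\mathscr{F}}
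\newcommand{\sG}{\mathscr{G}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\aff}{\mathbf{A}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ult}{\mathrm{ult}}
\newcommand{\Kb}{\breve{K}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\alb}{alb}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{Ax--Schanuel over $\mathbb{C}_p$ for the unipotent Albanese map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a global Ax--Schanuel theorem for the $p$-adic unipotent Albanese map of a variety of good reduction, in any dimension and depth. The atypical intersections of its graph with an algebraic subvariety, taken over all $\Cp$-points of all residue disks, lie above finitely many proper weakly special subvarieties. The result is unconditional and uniform in algebraic families. The main tool is a multiplicity estimate for Frobenius eigenfunctions on the Fargues--Fontaine curve.
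\end{abstract}

\maketitle

\section{Introduction}
Let $K$ be a finite extension of $\Q_p$, and let $X$ be a smooth, geometrically connected variety over $K$ of good reduction. By this we mean that $X$ has a model $\XX$ which is the complement of a relative normal crossings divisor in a smooth proper $\OO_K$-scheme. Fix $b \in \XX(\OO_K)$ and $n \geq 1$, and let $\Pi = \Pi_n^{\dR}$ be the depth $n$ quotient of the de Rham fundamental group. Kim's \emph{unipotent Albanese map} \cite{Kim}
\[
  j_n\colon \XX(\OO_{\Cp}) \to (\Pi/F^0)(\Cp)
\]
is given by iterated Coleman integrals, and is rigid analytic on each residue disk. The Chabauty--Kim method confines integral points to the preimage under $j_n$ of an algebraic subvariety, so one wants to know how the graph $\Gamma$ of $j_n$ meets algebraic subvarieties.

Put $N = \dim \Pi/F^0$. Let $V \subseteq X \times \Pi/F^0$ be a closed subvariety over $\Cp$, and let $W$ be an irreducible analytic component of $V \cap \Gamma$ over some residue disk. We call $W$ \emph{atypical} if $\codim W < \codim V + \codim \Gamma$, that is, if
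\[
  \dim W > \dim V - N.
\]
Hast \cite[Thm.~1.1]{Hast} proved that an atypical component over a $K$-rational residue disk lies above a proper weakly special subvariety of $X$, assuming the Ax--Schanuel conjecture for variations of mixed Hodge structure. That conjecture is now a theorem of Chiu \cite{Chiu} and of Gao and Klingler \cite{GK}. Dogra \cite{Dogra19} obtained a closely related unlikely intersection result by Ax's method, and Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} proved a general version for principal connections.

These results treat one component at a time. They yield finitely many exceptional subvarieties only on sets such as $\XX(\OO_K)$, which meet finitely many components. Over $\Cp$ there are infinitely many residue disks, and a single open disk can contain infinitely many components; both difficulties are discussed in \cite{Dogra25}. In this paper, we show that finitely many exceptional subvarieties suffice all the same.

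Let $\alb\colon X \to \Alb$ be the map to the semiabelian Albanese variety. A \emph{coset locus} is a subvariety $\alb^{-1}(a + H)$, where $H$ is a proper algebraic subgroup of $\Alb$. A coset locus is never all of $X$. Its irreducible components have non-dense monodromy in $\Pi$, so they lie in proper weakly special subvarieties.

\begin{theorem}
  \label{thm:main}
  Let $(V_t)_{t \in T}$ be an algebraic family of closed subvarieties of $X \times \Pi/F^0$, defined over $K$. There are proper algebraic subgroups $H_1, \dots, H_r$ of $\Alb_{\bar K}$ with the following property. For every $t \in T(\Cp)$, there are $a_1, \dots, a_r \in \Alb(\Cp)$ such that every atypical component of $V_t \cap \Gamma$, over every residue disk of $\XX(\OO_{\Cp})$, projects into
  \[
    \bigcup_{j=1}^{r} \alb^{-1}(a_j + H_j).
  \]
\end{theorem}

(Note: every subvariety over $\Cp$ belongs to such a family. If $X$ is an abelian variety, $n = 1$, and $V = X' \times \{0\}$, then $V \cap \Gamma$ is the set of torsion points of $X'$. So the theorem contains Raynaud's theorem \cite{Raynaud}, the Manin--Mumford conjecture, for abelian varieties of good reduction.)

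\begin{corollary}
  \label{cor:main}
  Let $Z \subseteq \Pi/F^0$ be a closed subvariety over $\Cp$ of codimension greater than $\dim X$. Then $j_n^{-1}(Z) \subseteq \XX(\OO_{\Cp})$ is contained in finitely many coset loci, whose number is bounded in terms of $X$, $n$ and the degree of $Z$. In particular, $j_n^{-1}(Z)$ is not Zariski-dense in $X$.
\end{corollary}
\begin{proof}
  The variety $V = X \times Z$ has dimension less than $N$, so every component of $V \cap \Gamma$ is atypical. The subvarieties of bounded degree in the affine space $\Pi/F^0$ form an algebraic family.
\end{proof}

The bound on the codimension is optimal. If $X$ is an abelian variety and $Z = \{0\}$, then $Z$ has codimension $\dim X$ and $j_1^{-1}(Z)$ is Zariski-dense.

The key input is a multiplicity estimate, Theorem \ref{thm:mult}. It says that a polynomial of degree $D$ in suitable Frobenius eigenfunctions vanishes to order $O(D)$ in $B_{\dR}^+$, even when its coefficients are arbitrary analytic functions of further variables. We deduce Theorem \ref{thm:main} from it in three steps:
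\begin{enumerate}
  \item Reduce to showing that a subvariety in which the points of $\Gamma$ are dense is generically transverse to the horizontal foliation.
  \item Attach Frobenius eigenfunctions to a generic sequence of such points by tilting, and pass to a limit.
  \item If transversality fails, construct a polynomial in these eigenfunctions that vanishes to too high an order.
\end{enumerate}

The closest earlier work dealing with all residue disks at once concerns abelian integrals. It includes the approach of Coleman \cite{Coleman} and Buium \cite{Buium} to Manin--Mumford, and its extensions by Dogra and Pandit \cite{DP} and by Dogra and Saha \cite{DS}. Tilting was applied to problems of Manin--Mumford type by Xie \cite{Xie} and Qiu \cite{Qiu}. We also borrow the fibre power argument of \cite{CHM} and \cite{Stoll}, the slope argument behind the algebraicity theorems for leaves of Bogomolov--McQuillan \cite{BM} and Bost \cite{Bost}, and the methods of local uniformization \cite{Zariski} and maximal contact from resolution of singularities.

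The paper is organized as follows. In \S\ref{section:torsor}, we carry out the first step. In \S\ref{section:mult}, which is independent of the rest, we prove the multiplicity estimate. The second and third steps occupy \S\ref{section:periods} and \S\ref{section:proof}. We give some consequences in \S\ref{section:chabauty} and open questions in \S\ref{section:future}.

Throughout, $\pi$ is a uniformizer of $K$, the residue field $k$ has $q$ elements, and $\Kb$ is the completed maximal unramified extension of $K$. We write $W_K(\cdot)$ for Witt vectors with coefficients in $\OO_K$, and $\varphi$ for the $q$-Frobenius.

\section{The path torsor and transversality}
\label{section:torsor}
In this section, we reduce Theorem \ref{thm:main} to a transversality statement.

Let $P \to X$ be the de Rham path torsor, a right $\Pi$-torsor with integrable connection. It underlies a torsor in overconvergent $F$-isocrystals \cite{CLS}. No power of the $K$-linear Frobenius has the eigenvalue $1$ on $\Lie \Pi$, so each $x \in \XX(\OO_{\Cp})$ has a unique Frobenius-invariant path $s(x) \in P_x$ \cite{Besser}. The section $s$ is analytic and horizontal on each residue disk, and is compatible with Frobenius, with the Galois action, and with extension of $K$. If we write points of $P$ as $y = s(x) g$, the connection form is $\omega = g^{-1} dg$. It is an algebraic $1$-form on $P$ with values in $\Lie \Pi$.

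The Hodge filtration gives a smooth surjection $P \to X \times \Pi/F^0$ with fibres $F^0$, which carries $s(x)$ to $(x, j_n(x))$ \cite{Kim}. Replacing $V$ by its preimage, we work from now on in $P$. Thus $\Gamma$ is the image of $s$, and a component is atypical if its dimension exceeds $\dim V - \dim \Pi$.

We need the local Ax--Schanuel theorem in the following form, which is the formal version of \cite[Thm.~A]{BCFN} for $P$. The proof is that of Ax \cite{Ax}.

\begin{lemma}
  \label{lemma:ax}
  Let $M = \Frac \bar K[[t_1, \dots, t_e]]$, and let $y \in P(M)$ be a horizontal point above $x \in X(M)$. If the Zariski closure of $x$ is not contained in a coset locus, then
  \[
    \trdeg_{\bar K} \bar K(y) \geq \dim \Pi + \rank(\partial x/\partial t).
  \]
\end{lemma}
\begin{proof}
  The components of $y^*\omega$ lie in $\Omega_{\bar K(y)/\bar K} \otimes M \subseteq \Omega_{M/\bar K}$ and vanish on the $\partial/\partial t_i$. So it suffices to show that they are linearly independent over $M$. Since $d\omega = -\frac12[\omega, \omega]$, their Lie derivatives along the $\partial/\partial t_i$ vanish. The space of linear relations among them is therefore defined over $\bar K$. Hence $y^*\omega$ takes values in a $\bar K$-subspace of $\Lie \Pi$ in which its components are independent, and the same equation shows that this subspace is a subalgebra.

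  If it is proper, a nonzero character of $\Pi$ kills it. The corresponding nonzero class in $H^1_{\dR}(X) = H^1_{\dR}(\Alb)$ then vanishes on a smooth dense open subset of the closure of $y$. This is impossible, because the Albanese variety of that open set surjects onto $\Alb$.
\end{proof}

\begin{proposition}
  \label{prop:transverse}
  Let $V \subseteq P$ be an irreducible closed subvariety over $\bar K$ whose projection to $X$ is not contained in a coset locus. If $V(\bar K) \cap \Gamma$ is Zariski-dense in $V$, then $\omega\colon T_y V \to \Lie \Pi$ is surjective for general $y \in V$.
\end{proposition}

We prove the proposition in \S\S\ref{section:periods}--\ref{section:proof}. First we deduce the main theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
  Consider first a single $V \subseteq P$ defined over $\bar K$. Let $V_1$ be an irreducible component of the $\bar K$-Zariski closure of the union of all atypical components. There is a dense set of points of $V_1$ at which $V_1 \cap \Gamma$ has dimension greater than $\dim V_1 - \dim \Pi$, so $\omega$ is not generically surjective on $V_1$. On closed polydisks, $V_1 \cap \Gamma$ is an affinoid over a finite extension of $K$, so its $\bar K$-points are dense in it, and hence in $V_1$. By Proposition \ref{prop:transverse}, $V_1$ lies above a coset locus. Thus finitely many coset loci contain the projections of all atypical components.

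  For a family, stratify $T$ so that $\dim V_t = d$ is constant, and fix $m > \dim T$. The closure $V^{(m)} \subseteq P^m$ of $\bigcup_t V_t^m$ is defined over $K$ and has dimension at most $md + \dim T$. A product of $m$ atypical components of $V_t \cap \Gamma$ has dimension at least
  \[
    m(d - \dim \Pi + 1) > \dim V^{(m)} - \dim \Pi^m.
  \]
  Let $\Sigma_t \subseteq \Alb(\Cp)$ be the image of the atypical components of $V_t \cap \Gamma$. By the first case, applied to $X^m$, all the sets $\Sigma_t^m$ are covered by fixed cosets $C_1, \dots, C_r$ of proper algebraic subgroups of $\Alb^m$.

  Let $l_j$ be least such that the projection $C_j'$ of $C_j$ to the first $l_j$ factors is not all of $\Alb^{l_j}$. The fibres of $C_j' \to \Alb^{l_j - 1}$ are cosets of one proper subgroup $H_j \subset \Alb$. Suppose $\Sigma_t$ is not contained in any set $\bigcup_j (a_j + H_j)$. Then we can choose $x_1, \dots, x_m \in \Sigma_t$ successively so that $(x_1, \dots, x_{l_j}) \notin C_j'$ for all $j$. This is a contradiction.
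\end{proof}

\section{A multiplicity estimate on the Fargues--Fontaine curve}
\label{section:mult}

\subsection{Statement}
\label{subsection:statement}
Let $E$ be a complete, algebraically closed, nontrivially valued extension of $\bar k$. Let $B = B_E$ be the Fargues--Fontaine ring with coefficients in $K$, and put $B_d = B^{\varphi = \pi^d}$. We use the following facts from \cite{FF}.
\begin{itemize}
  \item The Gauss norms of $B$ are all equivalent on $B_d$, and $B_0 = K$.
  \item The map $\beta \mapsto \sum_{j \in \Z} [\beta^{q^{-j}}] \pi^j$ is a bijection $\fm_E \to B_1$. For $d \geq 1$, a nonzero element of $B_d$ is a product of $d$ elements of $B_1$, uniquely up to order and $K^\times$.
  \item The line bundles on the curve $\operatorname{Proj} \bigoplus B_d$ are the $\OO(d)$, and $H^0(\OO(d)) = B_d$. Vector bundles have Harder--Narasimhan slopes, which add in tensor products. A bundle has a nonzero section if and only if it has a slope $\geq 0$, and semistable bundles of slope $0$ are trivial.
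\end{itemize}

Given a nonprincipal ultrafilter on the positive integers, let $E^{\ult}$ be the field of bounded sequences in $E$ modulo those with limit $0$. A sequence in $B_E$ that is bounded for every Gauss norm has a limit in $B_{E^{\ult}}$, because on each compact interval of radii it is uniformly approximated by sums $\sum_{|j| \leq J} [x_j]\pi^j$. These limits respect the ring operations, $\varphi$, and the norms. Bounded sequences in the Banach algebras $B/\xi^\ell$ below have limits in the same way.

Fix an untilt $\theta\colon B \to B/\xi = C$, and let $B_{\dR}^+$ be the $\xi$-adic completion of $B$. Fix a countable perfect field $\kappa$ with $\bar k \subseteq \kappa \subseteq \OO_E$, and put $L = W_K(\kappa)[1/\pi] \subseteq B$. Finally, fix $v_1, v_2, \ldots \in C$, with lifts $\tilde v_j \in B$. Put
\[
  \sF = \bigcup_m \sF_m, \qquad \sF_m = B_{\dR}^+[[T_1 - \tilde v_1, \dots, T_m - \tilde v_m]].
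\]
Let $\fm$ be the maximal ideal, $\nu$ the $\fm$-adic order, and $\KK$ the completion of $\Frac \sF$ for $\nu$. By an \emph{$L$-germ} we mean an analytic function on a neighbourhood of some $(v_1, \dots, v_m)$ in Berkovich affine space over $L$. An $L$-germ has a Taylor expansion in $\sF$. Let $\KK_0$ be the algebraic closure in $\KK$ of the field generated by these expansions.

\begin{theorem}
  \label{thm:mult}
  Let $R \subseteq \bigoplus B_d$ be a graded $K$-subalgebra with $\dim R_{\leq D} \asymp D^h$. In any homogeneous basis of $R$ there are elements $z_1, \dots, z_h$, and there is a constant $e$, such that
  \[
    \nu\Big(\sum_{|\alpha| \leq D} \mu_\alpha z^\alpha\Big) \leq \min_\alpha \nu(\mu_\alpha) + eD
  \]
  for all $D$ and all $\mu_\alpha \in \KK_0$.
\end{theorem}

Let $\sD$ be the set of $\KK_0$-derivations of $\KK$ that lower $\nu$ by a bounded amount. It is a $\KK$-vector space closed under brackets. We will show that $\sD$ has rank $h$ on $R$.

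Note that a derivation from a subfield of $\KK$ to $\KK$ that lowers $\nu$ by a bounded amount extends to such a derivation of $\KK$. Indeed, the residue characteristic is zero. Complete the subfield, and enlarge a coefficient field of it to one of $\KK$. Then extend by zero on a transcendence basis of the new coefficient field over the old one (and on a uniformizer, if the subfield is trivially valued). What remains is a finite extension.

We are free to enlarge $E$. So we assume that it is spherically complete, with value group $\mathbb{R}$ and residue field of cardinality greater than $2^{\aleph_0}$. Call a valued field \emph{small} if it has a countable dense subset. Any isometric embedding of a small field into $E$ then extends to any small extension of that field.

\subsection{Difference quotients}
We construct elements of $\sD$ from embeddings of fields that are close to the identity.

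\begin{lemma}
  \label{lemma:continuity}
  Let $E_1 \subseteq E$ be a closed, algebraically closed, nontrivially valued subfield containing $\kappa$. Let $\sigma_i\colon E_1 \to E$ be isometric $\kappa$-embeddings converging pointwise to the inclusion, and let $\delta_i \in K^\times$ tend to $0$. Let $\bb$ be a tuple in $B_{E_1}$ with $\sigma_i \bb - \bb = O(\delta_i)$ for each Gauss norm. If $f$ is a polynomial whose coefficients are $L$-germs in $T_1, \dots, T_m$, and $\nu(f(\bb)) \geq \ell$, then
  \[
    \delta_i^{-1}\big(f(\sigma_i \bb) - f(\bb)\big) \to 0 \quad \text{in the Banach algebra } \sF_m/\fm^{\ell - 1}.
  \]
\end{lemma}
\begin{proof}
  Rescale so that $|v_j| \leq 1$. Let $B^I$ be the completion of $B_{E_1}$ for a compact interval of radii whose interior contains that of $\xi$. Then $\theta$ and $v$ define a point of the adic spectrum of $B^I\langle T_1, \dots, T_m \rangle$. Let $\sG$ be the direct limit of the rings $\OO(\Omega)$, where $\Omega$ runs over connected rational subsets containing this point. It is a local ring with a Taylor expansion map to $\sF_m$.

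  The ring $\OO(\Omega)$ is noetherian \cite[Thm.~4.10]{Kedlaya}, and each of its maximal ideals lies over a maximal ideal $(\xi_1)$ of $B^I$ (\cite{Wear}, \cite[Thm.~3.4]{KM}). Its completed local rings are thus power series rings over the $\xi_1$-adic completions of $B^I$. In particular, it is a regular domain.

  \emph{Step 1: Every nonzero $g \in \sG$ has the form $\xi^a g_1$, where $g_1 \in \sG$ has a $T$-derivative (of order $\geq 0$) that is a unit. Here $a > 0$ occurs only if $\xi$ can be chosen in $B^I$, and we then so choose it.}

  Let $\mathfrak{r} \subset \OO(\Omega)$ be the preimage of $\xi \sF_m$, a prime ideal stable under the $\partial/\partial T_j$. If it is nonzero, then in the completion at a maximal ideal containing it, it generates a nonzero ideal stable under the $\partial/\partial T_j$. Such an ideal is generated by a power of $\xi_1$. So $\mathfrak{r}$ is a minimal prime over $\xi_1$, and we may take $\xi = \xi_1$. Since $\OO(\Omega)/\xi_1$ is regular, $\mathfrak{r}$ is generated by $\xi$ near our point. The claim follows from Krull's intersection theorem.

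  \emph{Step 2: Lipschitz elements.} Rational subsets are unchanged by small perturbations of their equations. So, for large $i$, the map $\sigma_i$ sends $\OO(\Omega)$ to the ring $\OO(\Omega_E)$ of the base change, fixing $T$. These maps are uniformly bounded and converge pointwise to the natural map. Let $\sG' \subseteq \sG$ consist of those $g$ with $\sigma_i g - g = O(\delta_i)$ on some $\Omega_E$. It is a subring containing $f(\bb)$, stable under the $\partial/\partial T_j$ and under inverting units of $\sG$.

  Suppose that $g_0 \in \sG'$ is a unit times $\xi^a$, and that $g \in \sG$ satisfies $g_0 g \in \sG'$. Then $g_0(\sigma_i g - g) = O(\delta_i)$. Multiplication by $\xi^a$ on $\OO(\Omega_E)$ is injective with closed image, so $g \in \sG'$.

  \emph{Step 3: Maximal contact.} Choose nonunits $g_1, \dots, g_r \in \sG'$ whose Jacobian matrix in $T$ has rank $r$ at our point, with $r$ maximal. Complete them by some of the $T_j$ to a system with invertible Jacobian. The dual derivations $D_1, \dots, D_m$ commute and preserve $\sG'$. For $u \in \sG'$, with $\alpha$ running over $\Z_{\geq 0}^r$, we have
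  \begin{equation}
    \label{eqn:taylor}
    u = \sum_\alpha \frac{g^\alpha}{\alpha!} (D^\alpha u)^\natural, \qquad \text{where } u^\natural = \sum_\alpha \frac{(-g)^\alpha}{\alpha!} D^\alpha u.
  \end{equation}
  These series converge geometrically where the $g_j$ are small, and so do their difference quotients. Hence $u^\natural \in \sG'$. Moreover, $u^\natural$ is killed by $D_1, \dots, D_r$, and $\nu(u^\natural) \geq \nu(u)$.

  We claim that $u^\natural$ is zero or a unit times a power of $\xi$. Otherwise, write $u^\natural = \xi^a u_1$ as in Step 1, and let $D^\beta u_1$ be a unit with $|\beta| > 0$ minimal. Write $D^\beta = D_j D^{\beta'}$, where necessarily $j > r$. By Step 2, $D^{\beta'} u^\natural/D^\beta u^\natural$ lies in $\sG'$. It is a nonunit whose $D_j$-derivative is a unit, which contradicts the maximality of $r$.

  \emph{Step 4: If $\sG'$ contains a unit times $\xi^a$ with $a > 0$, then $\theta(\sigma_i \xi) = O(\delta_i)$.}

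  Putting $T = \tilde v$, we get $(\sigma_i \xi)^a = O(\delta_i)$ in $B/\xi^a$. Up to a unit tending to $1$, we can write $\sigma_i \xi = \xi + \epsilon_i$ there, with $\|\epsilon_i\| \asymp |\theta(\sigma_i \xi)| \to 0$. Now $(\xi + \epsilon_i)^a = a\xi^{a-1}\epsilon_i + O(\|\epsilon_i\|^2)$, and the first term has norm $\asymp \|\epsilon_i\|$. This proves the claim.

  Finally, apply \eqref{eqn:taylor} to $u = f(\bb)$. Each term has order at least $\ell$. By Step 3, $u$ lies in the $\ell$-th power of the ideal of $\sG$ generated by $g_1, \dots, g_r$ and, in the situation of Step 4, by $\xi$. The image of each generator under $\sigma_i$ lies in $\fm + O(\delta_i)$. So, for $\ell \geq 2$, we have $\sigma_i u = O(\delta_i^2)$ and $u = 0$ modulo $\fm^{\ell - 1}$. For $\ell \leq 1$ there is nothing to prove.
\end{proof}

\begin{lemma}
  \label{lemma:many}
  Let $\bb \in \prod_j B_{d_j}$ be a finite tuple whose entries are not all in $K$. Then the $K$-vector space $\{\partial \bb : \partial \in \sD\} \cap \prod_j B_{d_j}$ is infinite-dimensional.
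\end{lemma}
\begin{proof}
  The degree one factors of the entries of $\bb$ correspond to finitely many nonzero elements of $\fm_E$. Adjoin them to $\kappa$ one at a time, taking completed algebraic closures. Let $E_1$ be the resulting small field. Let $\beta$ be the last element that enlarges the field, and $E_2$ the field preceding it.

  For $\epsilon \in E$ with $|\epsilon|$ less than the distance from $\beta$ to $E_2$, the substitution $\beta \mapsto \beta + \epsilon$ is an isometric $E_2$-embedding of $E_2(\beta)$. Fix a finite subset of $E_1$ and a precision. By continuity of roots, for all sufficiently small $\epsilon$ this embedding has an extension $\sigma_\epsilon$ to $E_1$ that fixes the finite subset to that precision. By unique factorization, the fibres of $\epsilon \mapsto \sigma_\epsilon \bb$ have cardinality at most $2^{\aleph_0}$. So the image has cardinality greater than $2^{\aleph_0}$, and is not totally bounded.

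  By Ramsey's theorem, there are $\delta \in K^\times$ and infinitely many of these embeddings $\sigma^{(0)}, \sigma^{(1)}, \dots$ such that the mutual distances of the $\sigma^{(l)} \bb$ lie in $(|\pi\delta|, |\delta|]$. Composing with an extension of the inverse of $\sigma^{(0)}$, we may assume that $\sigma^{(0)}$ is the inclusion.

  Now let the finite subset run through an exhaustion of a countable dense set, and let the precision increase. We obtain $\sigma_i^{(l)}$ and $\delta_i$ satisfying the hypotheses of Lemma \ref{lemma:continuity} for each $l$. The limits
  \[
    \dot\bb^{(l)} = \lim_i \delta_i^{-1}(\sigma_i^{(l)} \bb - \bb)
  \]
  along an ultrafilter are bounded, with mutual distances at least $|\pi|$. Since $K$ is locally compact, they span an infinite-dimensional space. By Lemma \ref{lemma:continuity}, the rule $f(\bb) \mapsto df(\bb) \cdot \dot\bb^{(l)}$ is a well-defined derivation that kills the $L$-germs and lowers $\nu$ by at most $1$.

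  The $\dot\bb^{(l)}$ are defined over a small subfield of $E^{\ult}$. Embed it in $E$ over a small field of definition of $E_1$, $\xi$ and the $\tilde v_j$. Our derivations then take values in $\KK$, and extend to elements of $\sD$.
\end{proof}

\subsection{Derivations of positive slope}
Let $\MM = \Frac \bigoplus B_d \subseteq \KK$. Its homogeneous elements of degree $d$ are the rational sections of $\OO(d)$. A \emph{split bundle} is a bundle $\VV = \bigoplus_{j=1}^{r} \OO(d_j)$. Its subbundles $\EE$ correspond to the subspaces of $\MM^r$ spanned by homogeneous vectors, and we denote the subspace by the same letter. The entries of the reduced echelon basis of $\EE$ are homogeneous; we call them the \emph{coordinates} of $\EE$. A derivation $\partial$, acting entrywise, induces a linear map $\EE \to \VV/\EE$ whose matrix consists of the derivatives of the coordinates.

Let $\sS$ be a finite set of subbundles of split bundles, and let $K(\sS)$ be the field generated by their coordinates. Consider the $\partial \in \sD$ that send each coordinate to a homogeneous element of the same degree. They define rational sections of $\bigoplus_{\EE \in \sS} \Hom(\EE, \VV/\EE)$, and these are the rational sections of a subbundle $\TT(\sS)$. Let $\TT^+(\sS) \subseteq \TT(\sS)$ be the part with positive slopes.

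\begin{lemma}
  \label{lemma:foliation}
  Let $\EE^0$ be a subbundle of a split bundle with $K(\EE^0) \neq K$. There are a field $\MM_1 \supseteq K(\EE^0)$, algebraically closed in $\MM$, derivations $\nabla_1, \dots, \nabla_r$ of $\MM_1$, and $\epsilon > 0$ such that:
  \begin{enumerate}
    \item On any finitely generated subfield, each $\nabla_i$ agrees with an element of $\sD$.
    \item Some $\nabla_i$ does not preserve $\EE^0$.
    \item Let $\EE_0$ be a subbundle of a split bundle, defined over $\MM_1$ and with slopes $\geq 0$. Put $\EE_{j+1} = \EE_j + \sum_i \nabla_i \EE_j$. Then the $\EE_j$ are subbundles, and $\EE_j/\EE_{j-1}$ has slopes $\geq \epsilon j$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  First, $\TT^+(\sS) \neq 0$ whenever $K(\sS) \neq K$. To see this, apply Lemma \ref{lemma:many} to the tuple of nowhere vanishing Pl\"ucker vectors of the members of $\sS$. Each resulting derivation gives a global section of $\TT(\sS)$. That section vanishes only if the derivation multiplies each Pl\"ucker vector by an element of $H^0(\OO) = K$. So $H^0(\TT(\sS))$ is infinite-dimensional, which forces a positive slope.

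  Call $\sS' \supseteq \sS$ \emph{rigid} over $\sS$ if $H^0(\TT(\sS')) \to H^0(\TT(\sS))$ is injective. This relation is transitive. In the rigid case the kernel of $\TT^+(\sS') \to \TT^+(\sS)$ has negative slopes, while a nonzero cokernel has positive degree. Hence
  \begin{equation}
    \label{eqn:degree}
    \deg \TT^+(\sS') \leq \deg \TT^+(\sS), \quad \text{with equality only if } \TT^+(\sS') \xrightarrow{\sim} \TT^+(\sS).
  \end{equation}
  Adjoining a subbundle whose coordinates are algebraic over $K(\sS)$ is clearly rigid.

  Here is a second rigid extension. Let $\NN(\sS)$ be the preimage of $\TT^+(\sS)$ under the surjection $\bigoplus \End(\VV) \to \bigoplus \Hom(\EE, \VV/\EE)$. The source is split, and the surjection is defined over $K(\sS)$. Let $\partial'$ give a global section of $\TT(\sS \cup \{\NN(\sS)\})$ that kills $K(\sS)$. If an echelon vector $w$ of $\NN(\sS)$ maps to the class of $\partial \in \sD$, then $\partial' w$ is homogeneous and maps to the class of $[\partial', \partial] \in \sD$. Also, $\partial'$ preserves the kernel of the surjection. So the bundle map that $\partial'$ induces on $\NN(\sS)$ comes from a map $\TT^+(\sS) \to \TT(\sS)/\TT^+(\sS)$, which is zero by slopes. Thus $\sS \cup \{\NN(\sS)\}$ is rigid over $\sS$.

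  Choose $\sS_1$ rigid over $\{\EE^0\}$ with $\deg \TT^+(\sS_1)$ minimal, and put $\TT = \TT^+(\sS_1) \neq 0$. By \eqref{eqn:degree}, $\TT^+(\sS') = \TT$ for all $\sS'$ rigid over $\sS_1$. Put $\sS_{l+1} = \sS_l \cup \{\NN(\sS_l)\}$, and let $\MM_1$ be the algebraic closure of $\bigcup_l K(\sS_l)$ in $\MM$. Then the $\MM$-vector space attached to $\TT$ is a space of derivations $\MM_1 \to \MM$ satisfying (1).

  Choose coordinates $x_1, \dots, x_r$ of members of $\sS_1$ for which $\partial \mapsto (\partial x_i)$ identifies this space with $\MM^r$, and let $\nabla_i$ be the dual basis. Since $\TT^+(\sS_l)$ is defined over $K(\sS_{l+1})$, the $\nabla_i$ map $K(\sS_l)$ into $K(\sS_{l+1})$. So they preserve $\MM_1$. Property (2) holds because $H^0(\TT) \neq 0$ injects into $H^0(\TT(\{\EE^0\}))$.

  For (3), suppose $\EE_j$ is a subbundle defined over $\MM_1$. Then $\sS_l \cup \{\EE_j\}$ is rigid over $\sS_1$ for large $l$, so differentiation is a map of bundles $\TT \otimes \EE_j \to \VV/\EE_j$. It follows that $\EE_{j+1}$ is a subbundle defined over $\MM_1$, and that there is a generically surjective map
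  \[
    \TT \otimes (\EE_j/\EE_{j-1}) \to \EE_{j+1}/\EE_j.
  \]
  Take $\epsilon$ to be the least slope of $\TT$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mult}}
Let $\VV_D = \bigoplus_{d \leq D} R_d^\vee \otimes \OO(d)$. The inclusion of $R$ in $\bigoplus B_d$ is a nowhere vanishing section $\lambda$ of $\VV_D$. Let $J_j \subseteq R_{\leq D}^\vee \otimes \KK$ be the span of the vectors $\partial_1 \cdots \partial_i \lambda$, with $i \leq j$ and $\partial_1, \dots, \partial_i \in \sD$.

The growth of $R$ gives $\trdeg R \leq h$. Let $a \leq h$ be the dimension of the space of restrictions of $\sD$ to $R$. Choose $z_1, \dots, z_a$ in the given basis and $\partial_1, \dots, \partial_a \in \sD$ with $\partial_i z_j = \delta_{ij}$. An element of $\sD$ that kills the $z_j$ kills $R$. The space of such elements contains the $[\partial_i, \partial_j]$ and is stable under brackets with the $\partial_i$. So $J_j$ is spanned by the $\partial^\alpha \lambda$ with $|\alpha| \leq j$, and
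\begin{equation}
  \label{eqn:jets}
  \dim J_j \leq (j + 1)^a.
\end{equation}

For an ideal $\fp$ of $R \otimes_K \MM$, let $\EE(\fp, D)$ be the annihilator of $\fp \cap (R_{\leq D} \otimes \MM)$. Let $\fp_0$ be the kernel of the multiplication map to $\MM$. Call a prime $\fp \subseteq \fp_0$ \emph{good} if there is a constant $c$ such that, for all $D \geq 1$, the space $\EE(\fp, D)$ is a subbundle of $\VV_D$ with slopes $\geq 0$ that lies in $J_{cD}$. The prime $\fp_0$ is good, since $\EE(\fp_0, D) = \OO\lambda$. As $R \otimes \MM$ has finite Krull dimension, there is a minimal good prime $\fp$.

We claim that $\fp = 0$. Suppose not. Since $\fp \cap R = 0$, the ideal $\fp$ is not defined over $K$. Let $R' \subseteq R$ be a finitely generated subalgebra over which $R$ is algebraic. Then $(\Frac R) \otimes \MM$ is integral over $(\Frac R') \otimes \MM$, so $\fp$ is minimal over the ideal generated by $\fp \cap (R' \otimes \MM)$. Therefore, for $D_0$ large and $\EE^0 = \EE(\fp, D_0)$, we have $K(\EE^0) \neq K$, and $\fp$ is defined over the algebraic closure of $K(\EE^0)$ in $\MM$.

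Apply Lemma \ref{lemma:foliation} to $\EE^0$, and let the $\nabla_i$ act on the second factor of $R \otimes \MM_1$. For $f \in R \otimes \MM_1$, let $o(f)$ be the least order of an iterated $\nabla$-derivative of $f$ that does not lie in $\fp$. Then $o(fg) \geq o(f) + o(g)$. In characteristic zero, the largest differential ideal inside a prime is prime, so the $f$ with $o(f) = \infty$ form a prime ideal. Its extension $\fp'$ to $R \otimes \MM$ is prime because $\MM/\MM_1$ is regular. By property (2), $\fp' \subsetneq \fp$.

Start the sequence in property (3) from $\EE_0 = \EE(\fp, D)$. By the Leibniz rule, $\EE_j$ is the annihilator of $\{f \in R_{\leq D} \otimes \MM_1 : o(f) > j\}$. So the $\EE_j$ increase to $\EE(\fp', D)$, which is therefore a subbundle with slopes $\geq 0$. Let $\rho(D)$ be its rank. As $\VV_D$ has slopes $\leq D$,
\begin{equation}
  \label{eqn:average}
  \epsilon \sum_j j \cdot \rank(\EE_j/\EE_{j-1}) \leq \deg \EE(\fp', D) \leq D \rho(D).
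\end{equation}

Let $f \in R_{\leq D} \otimes \MM_1$ have $o(f) < \infty$. The elements of $f^m (R_{\leq mD} \otimes \MM_1)$ have $o \geq m \cdot o(f)$, and they span a space of dimension $\rho(mD)$ modulo $\fp'$. Applying \eqref{eqn:average} in degree $2mD$ gives
\[
  \epsilon\, m\, o(f)\, \rho(mD) \leq 2mD\, \rho(2mD).
\]
Since $1 \leq \rho(D) = O(D^h)$, some power $m$ of $2$ satisfies $\rho(2mD) \leq 2^{h+1} \rho(mD)$. Hence $o(f) \leq 2^{h+2} D/\epsilon$, so the sequence $\EE_j$ is constant after $O(D)$ steps. By property (1), $\EE_j \subseteq J_{cD + j}$. Thus $\fp'$ is good, contrary to the minimality of $\fp$.

So $\fp = 0$, and $J_{cD}$ is all of $R_{\leq D}^\vee \otimes \KK$. By \eqref{eqn:jets}, $a = h$. Choose $e \geq 0$ such that each $\partial_i$ lowers $\nu$ by at most $e$. If $f = \sum \mu_\alpha z^\alpha$ has degree at most $D$, then
\[
  \mu_\alpha = \sum_{|\alpha + \beta| \leq D} \frac{(-z)^\beta}{\alpha!\, \beta!}\, \partial^{\alpha + \beta} f,
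\]
so $\nu(\mu_\alpha) \geq \nu(f) - eD$.
\qed

\section{Periods of Frobenius-invariant paths}
\label{section:periods}
In this section, we begin the proof of Proposition \ref{prop:transverse} and construct the algebra $R$ to which Theorem \ref{thm:mult} will be applied. We replace $K$ by finite extensions freely, so we may assume that $V$ is defined over $K$.

\subsection{Reduction to a tube}
\label{subsection:tube}
Choose a sequence $y_i = s(x_i) \in V(\bar K)$ and a nonprincipal ultrafilter such that every proper closed subset of $V$ misses almost all $y_i$. From now on, limits and the words ``almost all'' refer to this ultrafilter.

Choose an affine open $\XX^\circ \subseteq \XX$ with \'etale coordinates that contains almost all $x_i$. The sequences in $\OO_{\Cp}$, modulo those whose absolute values have limit $< 1$, form a valuation ring over $\bar k$ with algebraically closed fraction field. The $x_i$ define a point of $\XX^\circ_{\bar k}$ with values in this ring. Take a smooth alteration of the closure of its image \cite{deJong}. By the valuative criterion, the point lifts to the alteration, and it lands in an affine open set $\bar Y$ with \'etale coordinates.

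Enlarge $K$ so that $\bar Y$ is defined over $k$ and has a rational point. Lift $\bar Y \to \XX^\circ_k$ to a map $\YY \to \XX^\circ$ from a smooth affine formal scheme with \'etale coordinates $u$, and let $Y$ be the generic fibre of $\YY$. By Hensel's lemma, there are $p_i \in Y(\bar K)$ whose images in $X$ are within a fixed distance $\varrho_0 < 1$ of the $x_i$, and
\begin{equation}
  \label{eqn:generic}
  \lim_i |f(p_i)| = 1 \quad \text{for every function $f$ on $\YY_{\OO_{\Kb}}$ not divisible by $\pi$.}
\end{equation}
Let $\mathbf{D}$ be a closed polydisk of dimension $\dim X$ and radius $\varrho \in |\bar K^\times|$, with $\max(\varrho_0, |\pi|) < \varrho < 1$. Translation in the coordinates of $\XX^\circ$ extends $Y \to X$ to a map $Y \times \mathbf{D} \to X$, and $x_i$ is the image of a point $(p_i, w_i)$. By parallel transport, $P_{Y \times \mathbf{D}}$ is the pullback of $P_Y$.

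Give $Y$ the Frobenius lift $u \mapsto u^q$, and let $o \in Y(K)$ be a fixed point. Let $Q \subseteq P_Y$ be the smallest horizontal closed subscheme, over the affinoid algebra of $Y$, that contains $s(o)$. By Tannakian duality for unipotent connections on $Y$, it is a torsor under the monodromy group $U \subseteq \Pi$, and its horizontal functions are constant. By minimality, $Q$ and $U$ are stable under Frobenius.

Each residue disk of $Y$ contains a point fixed by a power of Frobenius. That power has a fixed point on the fibre of $Q$ there, since it does not have the eigenvalue $1$ on $\Lie U$. By uniqueness of invariant paths, $s$ therefore takes values in $Q$ on all of $Y$. So we may view $y_i$ as a point of $Q_{Y \times \mathbf{D}}$. Let $W \subseteq Q_{Y \times \mathbf{D}}$ be the integral closed subscheme cut out by the functions that vanish at almost all $y_i$. It maps dominantly to $V$.

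\begin{proposition}
  \label{prop:tube}
  The form $\omega$ has generic rank $\dim U$ on $W$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:transverse}, assuming Proposition \ref{prop:tube}]
  Let $\rho$ be the generic rank of $\omega$ on $V$. Choose $i$ such that $V$ and $W$ are smooth at $y_i$ and $\omega$ has its generic rank on both there. Let hats denote formal completions over $\bar K$. Writing $y = s(x) g$ defines a map $g\colon \hat V \to \hat \Pi$ of constant rank $\rho$. Its image is smooth, and contains $\hat U$ by Proposition \ref{prop:tube}. So $V' = g^{-1}(\hat U)$ is smooth of dimension $\dim V - \rho + \dim U$. It receives $\hat W$, so it is Zariski-dense in $V$.

  We work in the function field of $V'$. Let $\rho_x$ be the rank of $x$ on $V'$. Lemma \ref{lemma:ax} gives $\trdeg \bar K(s(x)) \geq \dim \Pi + \rho_x$. Since $s(x)$ has rank $\rho_x$ and $(s(x), g)$ has rank $\dim V'$, adjoining $g$ adds at least $\dim V' - \rho_x$ to the transcendence degree. Hence
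  \[
    \dim \Pi + \dim V' \leq \trdeg \bar K(s(x), g) = \trdeg \bar K(y, g) \leq \dim V + \dim U.
  \]
  This says that $\rho \geq \dim \Pi$.
\end{proof}

\subsection{Slopes}
We now extend scalars to $\Kb$, with $\varphi$ acting semilinearly. The slopes of $\varphi$ on $\OO(U)$ are $\geq 0$, because those on $H^1_{\dR}(X)$ are. After an unramified extension of $K$, they are integers. The slope decomposition gives $U = U^+ \rtimes U^0$, where $U^0$ has slope $0$ and
\[
  \OO(U^+) = \Kb \otimes_K S, \qquad S = \bigoplus_d S_d, \qquad S_d = \OO(U^+)^{\varphi = \pi^d}.
\]
Here $S$ is a polynomial ring on $h = \dim U^+$ generators of positive degree. Put $G = U^0(\Kb)^{\varphi}$, the group of $K$-points of a $K$-form of $U^0$.

Let $\sA = \OO(Y_{\Kb})$. Let $\tA$ be its completed extension defined by the universal pro-finite-\'etale cover of $\bar Y_{\bar k}$, with Galois group $\Delta$. Let $\mathfrak{o}$ be the perfection of the coordinate ring of that cover, a countable domain. Put
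\[
  \pA = W_K(\mathfrak{o})[1/\pi], \qquad \kappa = \Frac \mathfrak{o}, \qquad L = W_K(\kappa)[1/\pi].
\]
Any system $t$ of \'etale coordinates gives an embedding $\tA \to \pA$ with $t \mapsto [\bar t]$. The monomials $[\bar t^{a}]$ with exponents in $\Z[1/p] \cap [0, 1)$ then form an orthonormal basis of $\pA$ over $\tA$. Since $Q$ is a torsor in convergent $F$-isocrystals, parallel transport identifies its base changes along different such embeddings, compatibly with $\varphi$. We use $t = u$ unless we say otherwise.

\begin{lemma}
  \label{lemma:eta}
  There is a $\varphi$-invariant point $\eta \in Q(\pA)$, and it has the following properties:
  \begin{enumerate}
    \item The subscheme $Q^+ = \eta U^+$ is defined over $\tA$ and is horizontal.
    \item For $\sigma \in \Delta$ we have $\sigma(\eta) = \eta \chi(\sigma)$, where $\chi\colon \Delta \to G$ is a continuous homomorphism with Zariski-dense image in $U^0$.
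    \item For $c \in G$, the $\tA$-algebra $\OO(Q^+ c)$ has no nonzero proper horizontal ideal.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The torsor $Q$ has an $\sA$-point. Correcting it along a central series amounts to solving equations $\varphi(z) - \pi^d z = f$. For $d > 0$ a geometric series does this in $\pA$. For $d = 0$, Artin--Schreier theory does it in $\pA$, and in $\tA$ if $f \in \tA$. The invariant point is unique up to $U(\pA)^\varphi = G$, and likewise for $Q/U^+$. This gives $\chi$, and shows that $\eta \bmod U^+$ is defined over $\tA$. Its covariant derivative is a $\varphi$-invariant form with values in $\Lie U^0$. This form is zero, since $\varphi$ is topologically nilpotent on $1$-forms. So (1) holds.

  A nonzero element of $\tA$ has a nonzero Taylor series at every point of the spectrum, as one sees modulo $\pi$. So $\tA$ has constants $\Kb$ and no nonzero proper differential ideal. Now $\OO(Q)$ is a union of iterated extensions of the trivial connection. Hence the space $H$ of horizontal functions on $Q_{\tA}$ is a union of finite-dimensional $\varphi$-modules on which $\Delta$ acts unipotently. Also $H^\Delta = \Kb$. It follows that $H$ has slope $0$, because each nonzero isoclinic part has invariants. A nonzero character of $U^0$ killing $\chi(\Delta)$ would give a nonconstant element of $H^\Delta$. This proves (2).

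  The retraction $Q = Q^+ U^0 \to Q^+ c$ is horizontal and commutes with $\varphi$, so the horizontal functions on $Q^+ c$ have slope $0$. As $\OO(Q^+ c) \otimes \pA = \pA \otimes_K S$, they are constant. A nonzero horizontal submodule of an iterated extension of trivial connections over $\tA$ contains a nonzero horizontal element. This gives (3).
\end{proof}

\subsection{Tilting}
\label{subsection:tilting}
Let $C_0$ be a complete algebraically closed extension of $\Cp$ whose residue field has transcendence degree $\dim Y$ over $\bar k$. Choose a tuple $\zeta$ of $\dim Y$ elements of $\OO_{C_0^\flat}$ with algebraically independent residues. Put $\xi = \pi - [\pi^\flat]$.

Lift $p_i$ to the universal cover. Its reduction modulo $\pi$ is a point with values in $\OO_{\Cp^\flat}/\pi^\flat$. Let $u_i^\flat$ be a lift of its coordinates to $\OO_{\Cp^\flat}$. The point lifts uniquely to a point $\mathfrak{o} \to \OO_{C_0^\flat}$ with coordinates $u_i^\flat + \pi^\flat \zeta$. This gives a $\varphi$-equivariant map $\pA \to B_{C_0^\flat}$, and we let $\eta_i$ be the image of $\eta$.

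The power series defining $s$ on the residue disk of $p_i$ converge on the open unit polydisk. They can therefore be evaluated at this point, giving a $\varphi$-invariant point $s_i \in Q(B_{C_0^\flat})$. Write
\begin{equation}
  \label{eqn:period}
  s_i = \eta_i\, \gamma_i\, c_i, \qquad \gamma_i \in U^+(B_{C_0^\flat}), \quad c_i \in U^0(B_{C_0^\flat}).
\end{equation}
Both $\gamma_i$ and $c_i$ are $\varphi$-invariant. So $c_i \in G$, and $\gamma_i$ is a graded homomorphism $S \to \bigoplus B_d$.

\begin{lemma}
  \label{lemma:injective}
  The homomorphism $\gamma_i$ is injective.
\end{lemma}
\begin{proof}
  Use coordinates $t = u - \text{const}$ centred at a $\Kb$-point of the residue disk. Since $Q^+$ is horizontal, $s$ takes values in $Q^+ c_i$ on this disk. Let $0 \neq f \in S$. The function $y \mapsto f(\eta^{-1} y c_i^{-1})$ on $Q^+ c_i$ has an expansion $\sum_a [\bar t^a] f_a$, with the $f_a$ defined over $\tA$ and not all zero. By Lemma \ref{lemma:eta}(3), $f_a \neq 0$ implies that $f_a(s) \in \Kb[[t]]$ is nonzero. So $\gamma_i(f)$ is the value of the nonzero series $\sum_a [\bar t^a] f_a(s)$ at a point $\bar t = t_0 + \pi^\flat \zeta$, where $t_0$ is defined over $\Cp^\flat$.

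  View this series in the ring $B$ of a perfected closed polydisk over $\Cp^\flat$, of radius $< 1$ and containing that point, completed for one Gauss norm. The monomials $[\bar t^a]$, with exponents in $\Z[1/p]_{\geq 0}$, form an orthogonal basis over the corresponding ring for $\Cp^\flat$. So the series is nonzero there. Translation by $t_0$ is an automorphism of the perfected polydisk, so the $[(\bar t - t_0)^a]$ also form an orthogonal basis. Their values $[(\pi^\flat \zeta)^a]$ are orthogonal too. Evaluation at our point is therefore injective.
\end{proof}

Put $E = (C_0^\flat)^{\ult}$, with untilt $C = C_0^{\ult}$. By \eqref{eqn:generic}, the limit of the maps $\mathfrak{o} \to \OO_{C_0^\flat}$ sends nonzero elements to units. So $\kappa \subseteq \OO_E$ and $L \subseteq B_E$, and the limit of the $\eta_i$ is the point $\eta \in Q(L)$. Define
\[
  R_d = \Big\{\lim_i \gamma_i(f_i) : f_i \in S_d,\ \gamma_i(f_i) \text{ bounded}\Big\} \subseteq B_E^{\varphi = \pi^d}.
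\]
Then $R = \bigoplus R_d$ is a graded $K$-algebra. By Lemma \ref{lemma:injective}, each $\gamma_i$ induces a norm on $S_d$. Choosing orthogonal bases for these norms, and using that $K$ is locally compact, we find $\dim R_d = \dim S_d$. Hence $\dim R_{\leq D} \asymp D^h$.

\section{Proof of transversality}
\label{section:proof}
In this section, we prove Proposition \ref{prop:tube}. The points $y_i$ may be unbounded, and may come arbitrarily close to singular points of $W$. So we first need a form of local uniformization along the sequence.

\subsection{Germs along the sequence}
Fix $\ell \geq 1$ and put $\Lambda = B_{C_0^\flat}/\xi^\ell$. By \eqref{eqn:generic}, the points $\theta(\eta_i)$ converge to the point $\eta_\infty$ underlying $\eta \in Q(L)$ in the Berkovich space of $Q$ over $\Kb$. Let $\mathcal{Z}$ be the closed analytic subspace, defined near $\eta_\infty$, that is cut out by the maximal ideal of the local ring at $\eta_\infty$. Its local ring at $\eta_\infty$ is a field, and we may assume that $\mathcal{Z}$ is regular.

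\begin{lemma}
  \label{lemma:base}
  We have $\eta_i \in \mathcal{Z}(\Lambda)$ for almost all $i$.
\end{lemma}
\begin{proof}
  Every nonzero element of $\mathfrak{o}$ divides a nonzero function on $\bar Y_{\bar k}$. So the preimages of connected affinoid neighbourhoods $\Omega$ of the Gauss point of $Y_{\Kb}$ form a basis of neighbourhoods of the Gauss point of $\pA$. An equation $f$ of $\mathcal{Z}$ thus gives an element $f(\eta) \in \pA \mathbin{\widehat\otimes}_{\sA} \OO(\Omega)$ that maps to $0$ in $L$.

  The ring $\mathfrak{o}$ is a countable union of regular finite extensions of $\OO(\bar Y_{\bar k})$, so it is a projective module over that ring. Hence $\pA$ is a direct summand of an orthonormalizable $\sA$-module. As $\OO(\Omega)$ injects into the completed residue field of the Gauss point, we get $f(\eta) = 0$. Now specialize.
\end{proof}

Let $K^*$ be the field of all sequences in $K$, modulo equality for almost all $i$. Let $v$ be an $m$-tuple of bounded sequences in $C_0$, with limit $v_\infty \in C^m$. A \emph{germ in $v$} consists of a finite tuple $a$ of sequences in $K$ with limit $0$, together with an analytic function $f$ on an \'etale neighbourhood of the $C$-point $(\eta, v_\infty, 0)$ of $\mathcal{Z} \times \aff^m \times \aff^{|a|}$. We identify germs that agree after substituting $a = a_i$, for almost all $i$. The germs form a local ring $\sO(v)$ containing the bounded sequences in $K$. Let $\sO^*(v)$ be the ring obtained by inverting the nonzero ones; it is a $K^*$-algebra.

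Almost all the points $(\theta(\eta_i), v_i, a_i)$ lift to the \'etale neighbourhood, converging to the given point. The \emph{value} of $f$ is the resulting sequence in $C_0$, modulo equality for almost all $i$. Likewise, by Lemma \ref{lemma:base}, bounded lifts $\tilde v_i \in \Lambda^m$ of the $v_i$ define a ring homomorphism
\begin{equation}
  \label{eqn:lift}
  f \mapsto \big(f(\eta_i, \tilde v_i, a_i)\big)_i
\end{equation}
from $\sO(v)$ to bounded sequences in $\Lambda$. The limit of the sequence \eqref{eqn:lift} is $\bar f(\tilde v_\infty)$. Here $\bar f$ is the restriction of $f$ to $\eta$ and $a = 0$, which is algebraic over the $L$-germs at $v_\infty$. Every lift $\tilde v_\infty$ of $v_\infty$ to $B_E/\xi^\ell$ occurs as the limit of some choice of the $\tilde v_i$.

\begin{lemma}
  \label{lemma:uniformization}
  Given finitely many $f_j \in \sO^*(v)$, there are a tuple $v'$, no longer than $v$, and a tuple $\psi$ of germs in $v'$ with value $v$, such that each $f_j \circ \psi$ is the product of an element of $K^*$ and a unit of $\sO(v')$. In particular, $f_j \circ \psi = 0$ if $f_j$ has value $0$.
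\end{lemma}
\begin{proof}
  The \emph{order} of $f \in \sO(v)$ is the least order of a $v$-derivative of $f$ that is a unit. We first show that every germ is a $K^*$-multiple of a germ of finite order.

  Say $f$ is defined on the product of a connected affinoid $\Omega$ and a polydisk in $a$. Expand $f = \sum_l g_l(a) e_l$ in an orthonormal $K$-basis of $\OO(\Omega)$. Finitely many $g_l$, say for $l \leq l_0$, generate the ideal of all of them. By the open mapping theorem,
  \[
    f = \sum_{l \leq l_0} g_l(a) \Big(e_l + \sum_{l' > l_0} g_{ll'}(a)\, e_{l'}\Big).
  \]
  If $f \neq 0$, divide by the largest of the sequences $g_l(a_i) \in K$. We obtain a germ $f'$ whose restriction to $a = 0$ is a nonzero function on $\Omega$.

  Suppose $f'$ had infinite order. Then this function would vanish on an open subset of the fibre over $\eta_\infty$. Through a rigid point of that subset passes a section over an \'etale neighbourhood of $\eta_\infty$, whose local ring is a field. All $v$-derivatives would vanish along the section. So the function would vanish on the regular connected space $\Omega$, which is a contradiction.

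  The conclusion of the lemma is preserved by further substitutions, so we may treat a single $f$, of finite order $d$. We use induction on $m$, and then on $d$. If $d = 0$ we are done. Otherwise, after a $K$-linear change of coordinates, $\partial^d f/\partial v_m^d$ is a unit. Solve $\partial^{d-1} f/\partial v_m^{d-1} = 0$ for $v_m$ as a germ in the other variables. Replace $v_m$ by its difference $\epsilon$ from this solution, so that $\epsilon$ has limit $0$. If $\epsilon$ has value $0$, put $\epsilon = 0$ and reduce $m$.

  If not, write
  \[
    f = f_d\, \epsilon^d + \sum_{j \leq d - 2} f_j(v_1, \dots, v_{m-1})\, \epsilon^j,
  \]
  with $f_d$ a unit. By induction on $m$, we may assume that each $f_j$ is a unit times some $a_j \in K^*$. Substitute $\epsilon = a' \epsilon'$, where $a' \in K^*$ and $\epsilon'$ is bounded with nonzero limit. Divide by the largest of $a'^d$ and the $a_j a'^j$. At the limit of the other variables, the result is a nonzero polynomial in $\epsilon'$ of degree $\leq d$ with no term of degree $d - 1$. Such a polynomial has no nonzero root of multiplicity $d$, so the order has dropped.
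\end{proof}

We now describe the points $y_i$ by germs. Let $b' \in Q$ lie above $p' \in Y$, and let $v = (v^{Y}, w)$ have coordinates of absolute value $\leq \varrho$. For $g \in U^+$ and $c \in U^0$, let $y(b', v, g, c)$ be the parallel transport of $b' g c$ to the nearby point of $Y \times \mathbf{D}$ with coordinates $(u(p') + v^Y, w)$. By \eqref{eqn:period},
\[
  y_i = y(\theta(\eta_i), v_i, \theta(\gamma_i), c_i), \qquad \text{with } |v_i| \leq \max(\varrho_0, |\pi|) < \varrho.
\]
Append to $v$ the coordinates of $\theta(\gamma_i)$, scaled by an element of $K^*$ so that they are bounded. The coordinates of $c_i$ lie in $K^*$. So every function on $Q_{Y \times \mathbf{D}}$, and every polynomial in $g$, defines an element of $\sO^*(v)$ whose value is its sequence of values at the $y_i$.

Let $W^\circ = \{f_0 \neq 0\}$ be a smooth dense open subset of $W$ on which both $\omega$ and $\omega^0 = \omega \bmod \Lie U^+$ have constant rank. It contains almost all $y_i$.

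\subsection{The slope zero part}
We claim that $\omega^0$ is surjective on $W^\circ$.

Apply Lemma \ref{lemma:uniformization} to $f_0$ and to generators of the ideal of $W$. Substitute $a = a_i$ for one suitable index $i$, and choose a point of the fibre over $\eta$. We obtain a point $y(\eta, v, g, c_i)$ of $W^\circ$ over the completed algebraic closure $L'$ of $L$.

The image $p'$ of $\eta$ in $Y$ is fixed by $\Delta$. Parallel transport to $p'$ defines an analytic map from the part of $W^\circ$ above the polydisk $|v| \leq \varrho$ to $Q_{p'}/U^+$. This map is defined over $L^\Delta$ and has the same rank as $\omega^0$. Its image on $L'$-points contains $\eta c_i$. By Lemma \ref{lemma:eta}(2), it therefore contains $\eta\, \chi(\Delta)\, c_i$.

Suppose the rank is less than $\dim U^0$. Since $L'$ has a countable dense subset, the image is a countable union of closed submanifolds of smaller dimension. By Baire's theorem, one of them contains a nonempty open subset of the compact set $\eta\, \chi(\Delta)\, c_i$. But $\chi(\Delta)$ is a $p$-adic Lie group that is Zariski-dense in the unipotent group $U^0$, so its Lie algebra spans $\Lie U^0$. This contradiction proves the claim.

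\subsection{The auxiliary polynomial}
Suppose now that $\omega$ has rank less than $\dim U$ on $W^\circ$. Near $y_i$, write the points of $W^\circ$ as $y(\theta(\eta_i), v, g, c)$. By the claim, the locus $W_i = \{c = c_i\}$ is smooth, and $g\colon W_i \to U^+$ has constant rank at most $h - 1$. In particular, $h \geq 1$.

Let $\mathsf{D}_1, \dots, \mathsf{D}_r$ be vector fields generating $\ker \omega^0$ on $W^\circ$. They generate the tangent bundle of $W_i$. On $W_i$ we have $g^{-1} dg = \operatorname{Ad}(c_i)\omega$. So an iterated $\mathsf{D}$-derivative of a polynomial in $g$ is a polynomial in $g$ with coefficients in $\OO(W^\circ_{\Kb}) \otimes K^*$.

Let $z_1, \dots, z_h \in R$ be homogeneous. Write $z_j = \lim_i \gamma_i(f_{j,i})$, and put $f_j = (f_{j,i})_i \in S \otimes K^*$. Let $D$ and $\ell$ satisfy
\begin{equation}
  \label{eqn:count}
  \binom{D + h}{h} > \ell^{h-1}.
\end{equation}
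Consider the linear equations
\begin{equation}
  \label{eqn:system}
  \sum_{|\alpha| \leq D} \mu_\alpha \cdot \mathsf{D}_{j_1} \cdots \mathsf{D}_{j_l} \big(f(g)^\alpha\big) = 0 \quad \text{at } y_i, \qquad 0 \leq l < \ell,
\end{equation}
in the unknowns $\mu_\alpha$. They say that $\sum \mu_\alpha f^\alpha$ vanishes to order $\ell$ on a smooth germ of dimension at most $h - 1$. So they have rank at most $\ell^{h-1}$. Their coefficients are quotients of values of elements of $\sO^*(v)$. By \eqref{eqn:count}, there are $\mu_\alpha \in \sO^*(v)$ whose values are not all zero and solve \eqref{eqn:system}.

Apply Lemma \ref{lemma:uniformization} to the $\mu_\alpha$, to the left sides of \eqref{eqn:system} multiplied by a power of $f_0$, and to generators of the ideal of $W$. After rescaling by $K^*$, all the $\mu_\alpha$ lie in $\sO(v')$ and one of them is a unit, while the other germs vanish identically.

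Choose bounded lifts $\tilde v_i'$ and apply \eqref{eqn:lift}. For almost all $i$, we get a point
\[
  \tilde y_i = y(\eta_i, \tilde v_i, \tilde g_i, c_i) \in W^\circ(\Lambda)
\]
lifting $y_i$, and coefficients $\tilde\mu_{\alpha, i} \in \Lambda$ such that \eqref{eqn:system} holds at $\tilde y_i$. In the formal neighbourhood of $\tilde y_i$ in $W^\circ_\Lambda$, the locus $c = c_i$ is formally smooth over $\Lambda$. On it, $\sum \tilde\mu_{\alpha, i} f(g)^\alpha$ vanishes to order $\ell$ along the section $\tilde y_i$.

This locus has a second section. The point $y_i$ is algebraic and $\bar K \subseteq B_{\dR}^+$, so $y_i$ is itself a $\Lambda$-point of $W^\circ$. Both it and $s_i$ are values of the same horizontal power series $s$. By \eqref{eqn:period}, it therefore has $g = \gamma_i$ and $c = c_i$. The two sections agree modulo $\xi$, so
\[
  \sum_\alpha \tilde\mu_{\alpha, i}\, \gamma_i(f_{1,i})^{\alpha_1} \cdots \gamma_i(f_{h,i})^{\alpha_h} = 0 \quad \text{in } \Lambda.
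\]
All the terms are bounded. In the limit, $\sum \bar\mu_\alpha(\tilde v'_\infty) z^\alpha \equiv 0 \pmod{\xi^\ell}$ for every lift $\tilde v'_\infty$ of $v'_\infty$. A power series of $\fm$-adic order $j$ has $\xi$-adic order $j$ at a general lift. So, in the notation of \S\ref{subsection:statement},
\begin{equation}
  \label{eqn:vanishing}
  \nu\Big(\sum_{|\alpha| \leq D} \bar\mu_\alpha z^\alpha\Big) \geq \ell, \qquad \bar\mu_\alpha \in \KK_0, \qquad \min_\alpha \nu(\bar\mu_\alpha) = 0,
\end{equation}
provided that the coordinates of $v'_\infty$ are among the points $v_1, v_2, \dots$ chosen there.

Fix a homogeneous basis of $R$. Carry out this construction for every $h$-tuple $z$ from the basis and every pair $(D, \ell)$ satisfying \eqref{eqn:count}. There are countably many cases, so we can list all the resulting coordinates as $v_1, v_2, \ldots \in C$. Theorem \ref{thm:mult} now provides a tuple $z$ and an integer $e$ for which \eqref{eqn:vanishing} implies $\ell \leq eD$. But $\ell = (e + 1)D$ satisfies \eqref{eqn:count} when $D$ is large.

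This contradiction proves Proposition \ref{prop:tube}, and with it Proposition \ref{prop:transverse} and Theorem \ref{thm:main}.
\qed

\section{Implications for the Chabauty and Chabauty--Kim methods}
\label{section:chabauty}
For $n = 1$, we obtain a Chabauty-type statement with no restriction on the fields of definition of the points.

\begin{proposition}
  Let $A/K$ be a polarized abelian variety of good reduction, and let $\delta \geq 1$. There are proper algebraic subgroups $H_1, \dots, H_r$ of $A_{\bar K}$ with the following property. Let $V \subseteq A_{\Cp}$ be a closed subvariety of degree at most $\delta$. Let $\Sigma \subseteq A(\Cp)$ be a subgroup whose logarithms span a $\Cp$-subspace of dimension less than $\dim A - \dim V$. Then $V \cap \Sigma$ is contained in a union $\bigcup_{j=1}^r (a_j + H_j)$.
\end{proposition}
\begin{proof}
  For $X = A$, the map $j_1$ is the logarithm. Apply Theorem \ref{thm:main} to the family of products of such a $V$ with a linear subspace of $\Lie A$ of dimension less than $\dim A - \dim V$.
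\end{proof}

In the Chabauty--Kim method, $Z$ is the closure of the image of a Selmer variety. Its codimension tends to infinity with $n$ in the situations of \cite[Lemma 5.1]{Hast}. As soon as the codimension exceeds the dimension of the variety, Corollary \ref{cor:main} shows that the common zeros of the Chabauty--Kim functions are not Zariski-dense, even when they are taken over $\Cp$ and in all residue disks.

The uniformity in Theorem \ref{thm:main} also gives a weak form of Schanuel's inequality for the values of $j_n$ at individual points.

\begin{proposition}
  Let $(V_t)_{t \in T}$ be a family as in Theorem \ref{thm:main}, with $\dim V_t < N$. There are a finite extension $K'/K$ and proper algebraic subgroups $H_1, \dots, H_r \subset \Alb_{K'}$ with the following property. If $x \in \XX(\OO_{\bar K})$ and $(x, j_n(x)) \in V_t$ for some $t \in T(K)$, then for some $j$ the image of $x$ in $\Alb/H_j$ has degree at most $r$ over $K'$.
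\end{proposition}
\begin{proof}
  Take the subgroups given by Theorem \ref{thm:main}, and a field of definition $K'$ for them. All the conjugates of $x$ over $K'$ satisfy the same condition, so they lie above $r$ cosets $a_j + H_j$. One of these cosets accounts for a proportion at least $1/r$ of them. The Galois orbit of the image of $x$ in that quotient $\Alb/H_j$ therefore has at most $r$ elements.
\end{proof}

\section{Future directions}
\label{section:future}
The proof uses ultrafilters, and gives no bound on $r$ or on the degrees of the subgroups $H_j$. It would be useful for explicit Chabauty--Kim computations to have such bounds, and to know whether they can be taken independent of $p$.

We have also assumed good reduction and considered only integral points. Frobenius-invariant paths exist without these assumptions once a branch of the logarithm is chosen. We do not know whether Theorem \ref{thm:main} extends to that setting.

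\end{document}
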